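\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\CC{{\mathbb C}} \def\ZZ{{\mathbb Z}} \def\TT{{\mathbb T}}
\def\DD{{\bf D}} \def\OO{{\cal O}} \def\AAA{{\cal A}}
\def\ii{{\rm i}} \def\fp{{\rm f.p.}\!}
\def\QED{\hspace*{\fill}$\square$}
\begin{document}
\parskip3pt

\noindent{\LARGE\bf Marginal fields associated with \\[4pt]
families of conformal field theories}
\vskip7mm
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\small{\bf Abstract:}
We show that (i) every differentiable family of unitary two-dimensional
conformal field theories is generated by a marginal field, and that (ii)
the central charge is constant in such a family, while a theory without
marginal fields has only trivial differentiable deformations. We assume
Segal's axioms with a unique vacuum. Neither rationality nor an interface
between neighbouring theories is required.}

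\section{Introduction and results}

By a {\em surface} we mean a compact oriented Riemannian surface each of
whose boundary circles has a base point and a flat cylindrical collar.

A {\em unitary conformal field theory} of central charge $c$, in the
sense of Segal \cite{S} and in the metric form of \cite{G}, is a
separable Hilbert space $H$ with an antiunitary involution $J$, together
with an {\em amplitude} $Z(\Sigma)$ in the Hilbert tensor product
$H^{\otimes b}$ for every surface $\Sigma$ with $b$ boundary circles,
such that

(C1) $Z$ is invariant under isometries preserving orientation and base
points, and multiplicative on disjoint unions. Gluing two surfaces along
circles of equal length contracts their amplitudes with the bilinear
form $\langle J\,\cdot\,,\cdot\,\rangle$.

(C2) Reversal of the orientation replaces $Z(\Sigma)$ by
$J^{\otimes b}Z(\Sigma)$.

(C3) If $\sigma$ is locally constant near the boundary, rescaling the
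metric by $e^{2\sigma}$ multiplies $Z$ by
$\exp\frac c{24\pi}\int(|\nabla\sigma|^2+2K\sigma)$, where $K$ is the
Gauss curvature.

(C4) The cylinder of circumference $2\pi$, length $t$ and twist $\theta$
acts as $e^{-t(D-c/12)+\ii\theta S}$, with commuting self-adjoint
operators satisfying $|S|\leq D$. The kernel of $D$ is spanned by a unit
vector $\Omega=J\Omega$, and the amplitude of a rotationally symmetric
disc is a non-zero multiple of $\Omega$.

(C5) $Z$ is smooth along smooth families of surfaces.

As $e^{-tD}$ is Hilbert--Schmidt, $H$ is the sum of finite-dimensional
eigenspaces $H_\Delta$ of $D$. Finite sums of eigenvectors are called
{\em fields}, and the eigenvalues of $D$ and $S$ are their dimension and
spin. A field of dimension $2$ and spin $0$ is {\em marginal}.

Suppose $\Sigma$ contains a flat disc with centre $z$ and radius $\rho$.
We may remove it, make the metric cylindrical near the new boundary by a
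fixed radial conformal factor, and contract with $\xi\in H$. We normalize
this so that $\Omega$ restores $Z(\Sigma)$, and call it the {\em
insertion} $\xi[z,\rho]$. By (C3) and (C4),
$\xi[z,\rho]=((\rho/\rho')^D\xi)[z,\rho']$ for $\rho'>\rho$. For a field
$v$, the insertion $v(z)=(\rho^{-D}v)[z,\rho]$ is thus independent of
$\rho$. By (C1), whatever is placed inside a disc can be {\em fused} into
a single insertion on that disc. The {\em correlation function}
$\langle v_1(z_1)\cdots v_k(z_k)\rangle$ on the plane is the
$\Omega$-component of the fused vector.

A {\em differentiable family} is a family $Z_u$ of theories on the same
$(H,J)$, with $u$ in an interval, such that every $Z_u(\Sigma)$ is
continuously differentiable in $u$, the derivative being continuous along
smooth families of surfaces. The operators $D$ and $S$, the vacuum and
the central charge may all depend on $u$, and no bound uniform in
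$\Sigma$ is imposed. A field $v\in H_\Delta$ at $u_0$ is continued to
$u$ near $u_0$ by applying the spectral projection of $D_u$ for a small
interval around $\Delta$.

The following is our main result.

{\bf Theorem:} {\sl Let $Z_u$ be a differentiable family of unitary
conformal field theories. For every $u_0$ there are a marginal field $O$
of $Z_{u_0}$ and a linear map $f$ of its fields, preserving the
dimension, such that at $u=u_0$ all correlation functions satisfy}
\begin{equation}\label{main}
\begin{split}
\frac d{du}\langle v_1(z_1)\cdots v_k(z_k)\rangle
={}&\fp\int_\CC\langle O(z)\,v_1(z_1)\cdots v_k(z_k)\rangle\,d^2z\\
&+\sum_{a=1}^k\langle v_1(z_1)\cdots(fv_a)(z_a)\cdots v_k(z_k)\rangle.
\end{split}
\end{equation}

Here the integral over the complement of the $\varepsilon$-discs around
the $z_a$ has an expansion in powers of $\varepsilon$ and
$\log\varepsilon$, and f.p.\ is its constant term. The last sum is merely
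a change of basis. Hence, in a family with several parameters, the number
of directions which change the theory to first order is at most the
number of linearly independent marginal fields.

The same proof gives

{\bf Proposition 1:} {\sl The central charge is constant in every
differentiable family of unitary conformal field theories.}

These results settle the differentiable case of a long-standing problem
in the classification of two-dimensional theories. When the left and
right chiral observables are given and rational, the subfactor
construction of \cite{LR,R} produces local two-dimensional theories from
modular invariant coupling matrices. For equal chiral halves it yields
all the maximal ones \cite{BKL}, and a given coupling matrix has only
finitely many realizations \cite{IK}. These methods say nothing once the
chiral observables themselves may change, as they do when the radius of a
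compact boson is varied. It has been expected that all such continuous
parameters come from marginal fields \cite{S,KS}; see also the problems
on the moduli space in \cite{H}.

Formula (\ref{main}) is the usual starting point of conformal
perturbation theory \cite{C,RSZ}, and the constancy of $c$ is a familiar
consequence of it \cite{Z,C}. In those works the perturbing field is
given. The closest result in the converse direction is that of Komatsu,
Kusuki, Meineri and Ooguri \cite{KKMO}. They assume that neighbouring
theories are joined by a conformal interface with suitable properties,
and recover the marginal field from its displacement operator. Their
argument applies in any dimension. In two dimensions, the Theorem removes
the assumption. On the chiral side, rigidity has been proved for
particular vertex operator algebras, such as the simple affine ones at
positive integer level \cite{LQ}. Some hypothesis like (C4) is necessary:
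Liouville theory, which has continuous spectrum and no vacuum, satisfies
the gluing axioms for a continuum of central charges \cite{GKRV}.

When marginal fields are absent, the Theorem can be integrated.

{\bf Proposition 2:} {\sl Suppose that one member of a differentiable
family has no non-zero marginal field. Then any two members are related
by a linear bijection of their fields which preserves the dimensions and
all correlation functions.}

For a rational theory with coupling matrix $Z_{\lambda,\mu}$ which
satisfies (C1--5), the number of marginal fields is
$\sum Z_{\lambda,\mu}n_\lambda n_\mu$, where $n_\lambda$ is the
multiplicity of the conformal weight $1$ in the sector $\lambda$. If this
number vanishes, the theory is rigid among all unitary theories, whatever
their chiral observables.

\section{Proofs}

We shall cut the surface into small pieces of finitely many shapes and
apply the Leibniz rule. A plane cannot be cut in this way along closed
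curves. Two superposed planes can, once they are joined through a lattice
of holes. The holes change the amplitude, so we add the corrections back
exactly, and wherever a correction occurs we make further, smaller holes.
Lemmas 1--3 show that this process converges. Lemma 4 rearranges the
derivative as a sum of local insertions, and the Theorem follows when the
lattice spacing tends to zero.

Several ingredients have precedents. The second plane plays the role of
the opposite algebra in \cite{LR,R}. Lattice models were obtained from
conformal field theories by making holes in \cite{BR}. Lemma 2 is an
improvement in the manner of Symanzik \cite{Sy}, and the count in
Lemma 3(a) is of a kind used for adaptive meshes \cite{BDD}.

Let $u_0=0$, keep $u$ near $0$, and write a dot for the derivative at
$0$. Fix $\Lambda$, and let all $v_a$ be unit vectors of definite
dimensions $\Delta_a\leq\Lambda$. Constants $C$ depend only on the family
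and on $\Lambda$. In particular, they are {\em independent of the
parameters $r$ and $\ell$} introduced below. Constants $C_r$ may also
depend on $r$, and $C'$ on both.

{\em Sheets and holes.} Let $\TT=\CC/(N\ZZ+\ii N'\ZZ)$, with $N,N'$ large
powers of $2$. Take two sheets over $\TT$, the lower one with the
opposite orientation. An insertion on both sheets is a vector in
$H\otimes H$, and we put $\DD=D\otimes1+1\otimes D$. The fields $v_a$
are inserted on the upper sheet at distinct points of
$\frac{1+\ii}3+\ZZ+\ii\ZZ$. Let $\AAA(u)$ be the resulting amplitude.

A {\em square of level $j$} is a closed square of the grid
$2^{-j}\ZZ^2$. A {\em vertex} is a point $x$ with dyadic rational
coordinates, and its level $j(x)$ is the least $j\geq0$ with
$x\in2^{-j}\ZZ^2$. Distances between vertices and squares are taken in
the maximum norm.

To make a {\em hole} of size $h$ at $x$, remove the square of half-side
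$h$ centred at $x$ from both sheets and join the sheets along its rim.
We use only the sizes $h=\frac132^{-j(x)-t}$ with integers $t\geq40$.
Because of the factor $\frac13$, a rim crosses a smaller square only at
one third or two thirds of its side. Any two holes are disjoint or
nested, and a hole inside another one is omitted. No hole meets a field.
A segment of a grid line running from rim to rim, taken on both sheets,
is a closed geodesic with a cylindrical collar. We call it a {\em wall},
and take its midpoint on the upper sheet as base point.

The corners of a hole are cone points of angle $3\pi$. We smooth a cone
point by a fixed radial conformal factor within a radius $\rho$, and
multiply the amplitude by $\rho^{c/12}$. By (C3) and Gauss--Bonnet, the
result is invariant when the surface and all these radii are dilated
together. Halving one radius multiplies it by a fixed power of $e^c$.
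Choosing $\rho=h/10$, a hole at $x$ becomes an insertion $w[x,2h]$ with
$w\in H\otimes H$ independent of $h$. The vacuum component of $w$ is a
ratio of amplitudes of spheres, hence positive. We divide by it, a fourth
root at each corner, so that it equals $1$ for all $u$.

{\em Meshes.} To {\em refine towards a point $y$ down to level $j$} is to
divide into quarters every square of level $i\leq j$ at distance at most
$2^{-i}$ from $y$. A {\em mesh} arises from a partition into equal
squares by finitely many such refinements. Squares of a mesh which touch
differ in level by at most one. The {\em size} of a mesh is the number of
squares of all levels occurring in its construction. We also use meshes
in a disc of radius $8\rho$ about a lattice point, with $\rho$ a power of
$2$. They start from the $64$ squares of side $\rho$ around the centre,
and all holes, fields and refinement points are to lie within distance
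$\rho$ of the centre.

{\bf Lemma 1:} {\sl Take the two sheets over $\TT$ or over such a disc,
with finitely many holes. Cut along some walls, and let $\Sigma$ be a
union of components. Let a mesh of size $s$ be given such that these
walls run along its edges, every square meeting a hole has side less than
the size of that hole, and every field lies in a square of level $\geq0$.
At each vertex $x$ of the mesh interior to $\Sigma$, insert a vector
$\xi_x$ on the disc whose radius is $1/100$ of the side of the smallest
square at $x$. Then the amplitude has norm at most
$C^s\prod_x\|\xi_x\|$. Different components may be evaluated at different
values of $u$.}

{\em Proof of Lemma 1:} Change the smoothing radius of each cone point to
$1/10$ of the side of the square containing it. Likewise write each field
as an insertion on a disc of $1/100$ of that side. Each halving of a
radius costs a factor at most $C$, which we charge to the square of the
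corresponding level containing the point. Every square is charged a
bounded number of times, so the total is at most $C^s$.

Let $\Sigma'$ be $\Sigma$ with all insertion discs removed. It suffices
to bound $\|Z(\Sigma')\|^2$. By (C1) and (C2), this is the amplitude of
the double of $\Sigma'$ along its whole boundary. The edges of the mesh,
continued across the rims, are disjoint closed curves or arcs in
$\Sigma'$, and the arcs end perpendicularly on the boundary. They divide
$\Sigma'$ into $O(s)$ tiles lying over single squares. In the case of a
disc there is also one outer tile of fixed shape on each sheet. Up to
dilation, the tiles belong to one finite list which does not depend on
the sizes of the holes.

In the double, the cuts become disjoint closed analytic curves of
finitely many shapes. A conformal factor supported near each curve, and
depending only on its shape, makes its collar cylindrical. By (C3) this
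costs a bounded factor per curve. Distributing the normalizing powers of
the radii according to Gauss--Bonnet makes the amplitude of each doubled
tile invariant under dilation, so these amplitudes are bounded by $C$.
Finally, a contraction of Hilbert space tensors in which no tensor is
contracted with itself is bounded by the product of their norms. The
argument applies to each component separately. \QED

The next step is to combine holes so that they are almost invisible.
Given $r>0$, choose a polynomial $p(X)=\sum p_tX^t$ with $p(1)=1$ which
vanishes at $2^{-\Delta}$ for all eigenvalues $0<\Delta\leq r$ of $\DD$
at $u=0$. Given an integer $\ell\geq40$, put
$$W_x=\sum_tp_t\cdot\big(\hbox{hole of size }\tfrac132^{-j(x)-\ell-t}
\hbox{ at }x\big),\qquad E_x=1-W_x,$$
where $1$ means that nothing is done at $x$. If $x$ lies inside a larger
hole, then $W_x=1$ and $E_x=0$.

{\bf Lemma 2:} {\sl If nothing else meets the disc of radius
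$2^{-j(x)-33}$ about $x$, then $E_x$ is the insertion on this disc of a
vector of norm at most $C_r2^{-r\ell}$, for all $u$ in a neighbourhood of
$0$ depending on $r$ and $\ell$.}

{\em Proof of Lemma 2:} The vector is
$\Omega\otimes\Omega-(2^{34-\ell}/3)^\DD\,p(2^{-\DD})w$. Its vacuum
component vanishes. At $u=0$ so do its components of dimension at most
$r$, which gives the bound there. The vector is continuous in $u$. \QED

{\em The expansion.} Let $R$ be a set of vertices of level $0$, called
{\em roots}, and start from the squares of level $0$. At first the roots
are the only {\em active} vertices. We repeatedly take an unlabelled
active vertex $x$, in the order of activation with ties broken by a fixed
rule, and insert $1=W_x+E_x$. In the first term $x$ is labelled {\em
good}. In the second it is labelled {\em bad}, and we refine towards $x$
down to level $j(x)+1$. The corners of the quarters of all squares which
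this refinement prescribes to divide are {\em activated by $x$}, whether
or not they were active before. If $y$ is activated by $x$, then
\begin{equation}\label{step}
j(y)\leq j(x)+2,\qquad |x-y|\leq4\cdot2^{-j(y)}.
\end{equation}
We also allow some vertices to be {\em blocked}. These may become active
but are never labelled.

A {\em state} $\omega$ is a labelling reached in this way. It is {\em
final} if all active vertices which are not blocked are labelled. The set
of final states does not depend on the order of labelling. Write $m$ for
the number of bad vertices of a state. A bad vertex $x$ is {\em crowded}
if another active vertex has distance less than $2^{-j(x)-24}$ from it.

{\bf Lemma 3:} {\sl In every state, (a) at most $Cm$ squares are divided,
and (b) at most $m/2$ bad vertices are crowded.}

{\em Proof of Lemma 3:} Join each active vertex which is not a root to
its {\em parent}, the bad vertex which first activated it.

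(a) A divided square of level $i$ lies within $2^{-i}$ of the set $B_i$
of bad vertices of level $\geq i-1$. The parent relation makes $B_i$ a
forest. By (\ref{step}), the first vertex of each tree has level at most
$i$, and the edge from $z$ to its parent has length at most
$4\cdot2^{-j(z)}$. A tree of length $l$ comes within $2^{-i}$ of at most
$C(1+2^il)$ squares of level $i$. So at most
$C\sum_{z\in B_i}2^{i-j(z)}$ squares of level $i$ are divided. Summation
over $i$ gives (a).

(b) Let $U_x=\{z:0<|z-x|<2^{-j(x)-2}\}$. A vertex $z\in U_x$ has level
$j(z)>j(x)+2$. It is therefore not a root, its parent is not $x$, and
$|z-x|\geq2^{-j(z)}$. Passing to its parent increases $\log|z-x|$ by at
most $\log(1+4\cdot2^{-j(z)}/|z-x|)\leq\log5$. If $x$ is crowded, a chain
of parents starts within $2^{-j(x)-24}$ of $x$ and must leave $U_x$
outwards. All its members after the first are bad. Hence
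$$\sum_{z\in U_x,\ z\ \rm bad}\frac{2^{-j(z)}}{|z-x|}\ \geq\
\frac{22\log2-\log5}4\ >\ 3.$$
Now fix $z$. If $z\in U_x\cap U_{x'}$ with $x\neq x'$ and
$j(x)\leq j(x')$, then $|x-x'|\geq2^{-j(x')}>4|z-x'|$, and so
$|z-x|>3|z-x'|$. The sum of $2^{-j(z)}/|z-x|$ over all $x$ with
$z\in U_x$ is thus at most $3/2$. Comparing the two sums proves (b).
\QED

Let $\mu_u(\omega)$ be the amplitude with $W_x$ at the good and $E_x$ at
the bad vertices of $\omega$. To estimate it, expand all $W_x$, and $E_x$
at the crowded vertices, into their individual terms. Refine the mesh
towards the centre of each hole until Lemma 1 applies. For a hole at $y$
this adds $C\ell+C_r$ squares of level $\geq j(y)$. The squares of lower
level which it divides are neighbours of squares already divided. By
Lemma 3(a), the size of the mesh is at most
$s_0+(C\ell+C_r)(|R|+m)$, where $s_0$ counts the squares of level
$\leq0$.

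At a bad vertex $x$ which is not crowded, the squares of this mesh have
level at most $j(x)+26$. Either $x$ lies in a hole and the term vanishes,
or Lemma 2 bounds $\xi_x$. At the remaining vertices we take
$\xi_x=\Omega\otimes\Omega$. Lemmas 1 and 3(b) then give
\begin{equation}\label{bound}
|\mu_u(\omega)|\leq C^{s_0}\,(C_rC^\ell)^{|R|+m}\,2^{-r\ell m/2}.
\end{equation}
A state is a word of length at most $C(|R|+m)$ in the two labels, so at
most $C^{|R|+m+1}$ states have $m$ bad vertices.

Since $C$ is independent of $r$ and $\ell$, we can make
$C_rC^\ell2^{-r\ell/2}$ as small as we please, by choosing first $r$ and
then $\ell$ large. We make this choice once, for the finitely many
constants occurring up to the end of the proof of Lemma 4. Then the sum
of (\ref{bound}) over all states converges. The states which are not
final after $t$ steps have $m\geq t/C-|R|$, so their contribution tends
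to zero. Therefore
\begin{equation}\label{sum}
\AAA(u)=\sum_{\omega\ \rm final}\mu_u(\omega).
\end{equation}

{\bf Lemma 4:} {\sl There are radii $1\leq\rho_m\leq C(m+1)$ and an
absolutely convergent expansion $\dot\AAA=\sum_x\sum_{m\geq0}T_{x,m}$,
where $x$ runs over the vertices of level $0$, with the following
properties. All amplitudes are taken at $u=0$.

(a) If the disc of radius $4\rho_m$ about $x$ is embedded and contains no
field, then $T_{x,m}$ is $\AAA$ with an additional insertion
$\xi_m[x,\rho_m]$. The vector $\xi_m\in H\otimes H$ is independent of
$x$, of $\TT$ and of the fields. It is invariant under quarter turns, and
$\|\xi_m\|\leq C'e^{-m}$.

(b) If that disc contains a field $v(z)$, and the disc of radius
$64\rho_m$ about $z$ is embedded and contains no other field, then
$T_{x,m}$ is obtained by replacing $v(z)$ by an insertion on the latter
disc. This vector depends only on $m$, on $x-z$ and linearly on $v$, and
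its norm is at most $C'e^{-m}$.

(c) For a fixed ratio $N'/N$ and a fixed number of fields, every
$|T_{x,m}|$ is at most $e^{-m}$ times a polynomial in $N$.}

{\em Proof of Lemma 4:} We first differentiate (\ref{sum}), taking all
vertices of level $0$ as roots and blocking none. In a final state every
vertex of the mesh is labelled. A square containing a bad vertex $x$ has
level at least $j(x)+2$, so it contains no second bad vertex. Group
together the four squares at each bad vertex. We call these groups, and
the remaining single squares, {\em regions}. All vertices on the boundary
of a region are good. So each edge of this boundary is either covered by
holes or carries exactly one wall. Cutting along these walls divides the
surface into {\em pieces}, one over each region.

When all $W_x$ and $E_x$ are expanded, the pieces have finitely many
shapes up to dilation; this list depends on $r$ and $\ell$. The regions
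have level at most $2m$. The amplitude of a piece is thus obtained from
one of finitely many differentiable amplitudes by changing the radii at
its cone points, and that of its field if it has one, by factors at most
$2^{2m}$. Its difference quotients at $u=0$ are therefore bounded by
$C'C^m$.

Write $\mu_u(\omega)-\mu_0(\omega)$ as a telescoping sum over the pieces.
In each summand we use the bound just obtained for one piece, and Lemma 1
for all the others. At most one factor from Lemma 2 is lost, so the
estimate (\ref{bound}) survives with different constants. Dominated
convergence gives
\begin{equation}\label{leibniz}
\dot\AAA=\sum_{\omega\ \rm final}\ \sum_Q\nu_Q(\omega).
\end{equation}
Here $Q$ runs over the regions of $\omega$, and $\nu_Q(\omega)$ is
$\mu_0(\omega)$ with the amplitude of the piece over $Q$ replaced by its
derivative.

Next we localize (\ref{leibniz}). Regard $Q$ as a closed region together
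with the list of its active vertices and their labels. Fix $Q$, and block
all vertices in it which are not listed. Consider a final state of this
blocked expansion, for any set of roots, in which the listed vertices are
active and have the listed labels. Call such a state {\em adapted}.

A hole at a vertex outside $Q$ can meet $Q$ only if that vertex is a
corner of a larger square containing one of the squares of $Q$. In an
adapted state these larger squares are all divided, so their corners are
labelled. Thus the piece over $Q$ is present, and $\nu_Q(\omega)$ is
defined. Further insertions of $1=W_x+E_x$ at vertices which are not
blocked do not affect this piece. Lemma 1, applied to its complement,
bounds $\nu_Q$ as in (\ref{bound}), both for adapted states and for their
continuations. As in (\ref{sum}), it follows that $\nu_Q(\omega)$ is the
sum of $\nu_Q$ over the final states obtained from $\omega$ by adding the
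remaining roots.

Given a final state of the blocked expansion with all roots, let $A(R)$
be the set of vertices which are active when only the roots in $R$ are
used. Then $A(R)=\bigcup_{x\in R}A(\{x\})$. Put $I(R)=1$ if $A(R)\cap Q$
consists exactly of the listed vertices, with the listed labels, and
$I(R)=0$ otherwise. The states contributing to (\ref{leibniz}) for this
$Q$ are precisely those with $I(\hbox{all roots})=1$. By M\"obius
inversion,
$$I(\hbox{all roots})=\sum_R\hat I(R),\qquad
\hat I(R)=\sum_{R'\subset R}(-1)^{|R\setminus R'|}I(R').$$
The number $\hat I(R)$ depends only on the final state $\omega$ for the
roots $R$, and $|\hat I(R)|\leq2^{|R|}$. It vanishes unless $\omega$ is
adapted. It also vanishes unless $A(\{x\})$ meets $Q$ for every $x\in R$,
for otherwise the terms with and without $x$ cancel. Summing over the
continuations of $\omega$, we obtain
\begin{equation}\label{local}
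\dot\AAA=\sum_{Q,R,\omega}\hat I(R)\,\nu_Q(\omega).
\end{equation}

In a non-zero term, $R$ is not empty, and each root is bad or lies in
$Q$. Hence $|R|\leq m+9$. By (\ref{step}), the roots, the bad vertices
and $Q$ are connected by $O(m+1)$ steps of bounded length. So at most
$C^{m+1}$ triples $(Q,R,\omega)$ with $m$ bad vertices have a given root
$x$, and all their holes lie within distance $C(m+1)$ of $x$. Divide each
term of (\ref{local}) equally among its roots, and let $T_{x,m}$ be the
sum of the shares of $x$. Choose a power of two $\rho_m\leq C(m+1)$ for
which this distance is at most $\rho_m/8$.

For (a), fuse each term on the disc of radius $\rho_m$ about $x$. Use a
mesh in this disc which is refined to level $0$ only near the active
vertices. By connectedness it has at most $C(1+m2^{-i})$ squares of side
$2^i$, so that $s_0\leq C(m+1)$. The estimate (\ref{bound}) now bounds
the norm of the fused vector. Summing over the triples gives
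$\|\xi_m\|\leq C'e^{-m}$ by our choice of $r$ and $\ell$. The
construction commutes with lattice translations and quarter turns, and
does not involve anything outside the disc.

For (b), do the same on the disc of radius $32\rho_m$ about $x$, refining
also towards $z$. This adds $O(1+\log(m+1))$ squares. The passage to the
disc about $z$ is uniformly bounded by (C5). For (c), use a mesh on $\TT$
starting from squares of side $\min(N,N')/8$. Then
$s_0\leq Cm+O(\log N)$. \QED

{\em Proof of the Theorem:} Let $P_\Delta$ be the spectral projections of
$\DD$, and define
$$\OO_\Delta=\sum_m\rho_m^\Delta P_\Delta\xi_m\qquad(\Delta\leq2).$$
Choose $q>2$ such that $\DD$ has no spectrum in $(2,q)$. Call a term
$T_{x,m}$ {\em short} if the distance $d$ from $x$ to the nearest field
exceeds $4\rho_m$, and {\em long} otherwise. By Lemma 4(a), as long as
the discs are embedded, the short terms at $x$ add up to the insertion
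\begin{equation}\label{short}
\sum_{\Delta\leq2}\OO_\Delta(x)+\zeta[x,d/4],\qquad\|\zeta\|=O(d^{-q}).
\end{equation}

Now fix a torus $\TT$ whose sides are powers of $2$, and distinct points
$z_a$ which differ from $\frac{1+\ii}3$ by vertices. Write
$V=v_1(z_1)\cdots v_k(z_k)$, and $\langle\,\cdot\,\rangle_\TT$ for the
amplitude on two sheets. Apply Lemma 4 to the dilated torus $n\TT$, where
$n\to\infty$ through powers of $4$. For large $n$, the points $nz_a$ lie
in $\frac{1+\ii}3+\ZZ+\ii\ZZ$. Dilation replaces each $v_a$ by
$n^{-D_u}v_a$, so
\begin{equation}\label{lhs}
n^{\sum\Delta_a}\dot\AAA=\frac d{du}\langle V\rangle_\TT
-\log n\sum_a\langle\cdots(\dot Dv_a)(z_a)\cdots\rangle_\TT,
\end{equation}
where $\dot D$ is the derivative of $D_u$ compressed to each $H_\Delta$.
By Lemma 4(c), the terms with $m$ larger than a small fixed multiple of
$n$ are exponentially small and may be dropped.

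Let $\varphi$ be a smooth radial function which is $1$ for $|z|\leq1$ and
$0$ for $|z|\geq2$, and put $\psi(z)=\varphi(z)-\varphi(2z)$. Fix a small
power of two $\varepsilon$. We split the sum of the short terms over $x$
with the partition of unity consisting of the functions
$$\varphi(x-nz_a),\qquad\psi(2^{-t}(x-nz_a))\quad
(2\leq2^t\leq\varepsilon n),$$
and of a remainder $\chi(x/n)$, where $\chi$ is smooth and vanishes near
the $z_a$.

By (C5) and Poisson summation, the lattice sums of the $\OO_\Delta(x)$ in
(\ref{short}) differ from the corresponding integrals by errors which
decrease faster than any power of the scale. For the part with $\chi$,
the vectors $\zeta$ contribute $O(n^{2-q})$ to (\ref{lhs}). On the $t$-th
annulus about $nz_a$, fuse the errors and the vectors $\zeta$ with $v_a$.
This gives an insertion
$$2^{-t\Delta_a}\,\eta_t[nz_a,2^{t+2}],\qquad
\|\eta_t\|=O(2^{-t(q-2)}).$$
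We put the whole part with $\varphi$ into $\eta_0$. By Lemma 4(b), each
long term can be included in an $\eta_t$ with $2^t$ comparable to
$\rho_m$, without changing the bound. The vectors $\eta_t$ depend
linearly on $v_a$, and not on $n$, on $\TT$ or on the other fields.

After rescaling to $\TT$, their contribution to (\ref{lhs}) replaces
$v_a(z_a)$ by
$$\sum_{2^t\leq\varepsilon n}(2^t/n)^{-\Delta_a}\,
\eta_t[z_a,2^{t+2}/n].$$
The components of dimension greater than $\Delta_a$ contribute $o(1)$, by
dominated convergence. A component of dimension $\Delta'\leq\Delta_a$
contributes $n^{\Delta_a-\Delta'}w_{\Delta'}(z_a)+o(1)$, where
$w_{\Delta'}=4^{\Delta'}\sum_{t\geq0}2^{t(\Delta'-\Delta_a)}
P_{\Delta'}\eta_t$. Thus (\ref{lhs}) equals
\begin{equation}\label{rhs}
\begin{split}
&\sum_{\Delta\leq2}n^{2-\Delta}\int_\TT
\Big(1-\sum_a\varphi(n(z-z_a))\Big)
\langle\OO_\Delta(z)V\rangle_\TT\,d^2z\\
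&\qquad+\sum_a\sum_{\Delta'\leq\Delta_a}n^{\Delta_a-\Delta'}
\langle\cdots w_{\Delta'}(z_a)\cdots\rangle_\TT+o(1).
\end{split}
\end{equation}

The component of dimension $\Delta'$ in the fusion of $\OO_\Delta(z)$
with $v_a(z_a)$ is homogeneous of degree $\Delta'-\Delta-\Delta_a$ in
$z-z_a$. So the integral in (\ref{rhs}) is its finite part plus an
asymptotic series of terms in which $v_a$ is replaced by a field of
dimension $\Delta'$. The coefficient of such a term is
$n^{\Delta-2+\Delta_a-\Delta'}$, with an additional multiple of $\log n$
when the exponent is zero. Up to $o(1)$, both (\ref{lhs}) and (\ref{rhs})
are therefore finite linear combinations of $1$, $\log n$, $n^\alpha$ and
$n^\alpha\log n$ with $\alpha>0$. Comparing the constant terms, and
writing $\OO=\OO_2$, we find
\begin{equation}\label{torus}
\frac d{du}\langle V\rangle_\TT=
\fp\int_\TT\langle\OO(z)V\rangle_\TT\,d^2z
+\sum_a\langle\cdots(Fv_a)(z_a)\cdots\rangle_\TT.
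\end{equation}
Here $F$ is a linear map from fields of dimension at most $\Lambda$ into
$H\otimes H$ which preserves the dimension. Neither $\OO$ nor $F$ depends
on $\TT$ or $V$. By continuity, (\ref{torus}) holds for all distinct
$z_a$. It also holds when there are no fields.

It remains to remove the lower sheet. Write
$$\OO=O\otimes\Omega+\sum_sA_s\otimes B_s,$$
where $B_s$ has dimension $\beta_s>0$ and $A_s$ has dimension
$2-\beta_s$. The field $O$ has dimension $2$ and is invariant under
quarter turns. As $|S|\leq D$, its spin is zero, so $O$ is marginal.

Let $[\,\cdot\,]_L$ be the normalized expectation on a single square
torus of side $L$. Dividing (\ref{torus}) by the amplitude without fields
expresses $\frac d{du}[V]_L$ by the same formula, with the integrand
\begin{equation}\label{conn}
[O(z)V]_L-[O]_L[V]_L+\sum_s[B_s]_L\big([A_s(z)V]_L-[A_s]_L[V]_L\big).
\end{equation}
Let $L\to\infty$, and let $\delta>0$ be smaller than all positive
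dimensions. Fuse $V$ into one vector. Its vacuum component cancels in
each difference in (\ref{conn}). By scaling, the remaining components
give, for a field $A$ of dimension $\Delta$ and $z$ outside a fixed disc,
$$[A(z)V]_L-[A]_L[V]_L=O(|z|^{-\Delta-\delta})$$
uniformly in $L$. Since $[B_s]_L=O(L^{-\beta_s})$, the sum over $s$
contributes $O(L^{-\delta})$ to the integral. The first difference
converges dominatedly to the integrand of (\ref{main}). In $Fv_a$, only
the component of the form $fv_a\otimes\Omega$ survives, and this defines
$f$.

On the left-hand side, $[V]_L$ is a fixed differentiable functional
applied to $L^{-D_u}$ times the fused vector. Now $L^{-D_u}$ is the
projection onto the vacuum plus the $(\log_2L)$-th power of a
differentiable operator of norm less than $1$. Hence $[V]_L$ converges to
$\langle V\rangle$ together with its derivative. This proves (\ref{main})
for all fields of dimension at most $\Lambda$.

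The pairs $(O,f)$ with this property form a non-empty finite-dimensional
affine space for every $\Lambda$. An inverse limit of such spaces is not
empty, so one pair works for all fields. \QED

{\em Proof of Proposition 1:} Use (\ref{torus}) without fields, on a
torus with sides $L$ and $L'$. By (C4), each sheet has the amplitude
${\rm Tr}\,e^{-2\pi(L'/L)(D-c/12)}$. Divide by $L'$ times the total
amplitude and let $L'\to\infty$. This shows that $\dot c$ is a constant
multiple of the vacuum expectation value of $\OO$ on two cylinders.

Let $v$ be a field of dimension $h+\bar h$ and spin $h-\bar h$, and let
$e_\kappa(v)$ be its expectation value on the cylinder
$\CC/2\pi\ii\kappa^{-1}\ZZ$. By scaling,
$e_\kappa(v)=\kappa^h\bar\kappa^{\bar h}e_1(v)$. The map
$z\mapsto\frac2\kappa\tanh\frac{\kappa z}2$ identifies this cylinder with
the sphere minus two points. It depends smoothly on $\kappa^2$, also at
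$\kappa=0$. By (C5), so does $e_\kappa(v)$. Hence $e_1(v)=0$ unless $h$
and $\bar h$ are even integers.

A tensor of total dimension $2$ can therefore contribute only if one
factor is $\Omega$ and the other has spin $\pm2$. Such tensors change
sign under a quarter turn, so they do not occur in $\OO$. Thus
$\dot c=0$, and the point $u_0$ was arbitrary. \QED

{\em Proof of Proposition 2:} The set of $u$ without marginal fields is
open, by continuity of the joint spectrum of $D$ and $S$. On this set
(\ref{main}) holds with $O=0$. By (C2), complex conjugation of a
correlation function applies $J$ to the fields and conjugates their
positions. We may therefore replace $f$ by $\frac12(f+JfJ)$.

On the $J$-real part of $H_\Delta$ consider the symmetric form
$$b(v,v')={\rm Re}\,\langle v(-\ii)\,v'(\ii)\rangle.$$
By (C1) and (C2), $b(v,v)$ is a positive multiple of the squared norm of
the vector which $v$ creates on the boundary of a half-plane. A change of
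local coordinate with derivative $1$ alters a field only by fields of
lower dimension, as one sees by rescaling the coordinate and using (C5).
So this vector is non-zero for $v\neq0$, and $b$ is positive definite.

Differentiate the scaling law of the two-point function with respect to
$u$, and use (\ref{main}). The coefficient of the logarithm of the scale
gives $b(\dot Dv,v')+b(v,\dot Dv')=0$. Since $\dot D$ is self-adjoint and
commutes with $J$, testing on its real eigenvectors shows that
$\dot D=0$. The spectrum of $D$ is thus locally constant, and so are the
integer spins in each eigenspace. It follows that the set of $u$ without
marginal fields is also closed, and hence is the whole interval.

Choose $b$-orthonormal real bases of the $H_\Delta$, differentiable in
$u$. In these bases (\ref{main}) holds with a real $f$, which is
antisymmetric because $b$ is constant. Consider any finite collection of
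values of correlation functions. All polynomials in their real and
imaginary parts which are invariant under the orthogonal groups of the
$H_\Delta$ have derivative zero. Such polynomials separate the orbits of
a compact group. So for two members of the family, any finite collection
of values is matched by an element of the product of these orthogonal
groups. By compactness of the product, one element matches all of them.
\QED

\section{Conclusion}

We have proved that the derivative of a family of unitary conformal field
theories is the integral of a marginal field, up to a change of basis.
The locality of the deformation, which conformal perturbation theory
assumes, follows from the gluing axioms by an exact expansion on two
sheets. The central charge cannot vary differentiably, and theories
without marginal fields are rigid, whether they are rational or not.

The results are stated for Euclidean theories with equal left and right
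central charges, and they concern differentiable families. We have not
shown that a theory without marginal fields cannot be a limit of a
sequence of inequivalent theories, nor that the set of central charges is
countable.

\end{document}
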